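\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{convent}{Conventions}
\newtheorem*{out}{Outline}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\FF}{\mathbb F_2}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\map}{map}

\begin{document}
\title{One suspension makes configuration spaces homotopy invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F(M,k)$ be the space of ordered configurations of $k$ points in a closed connected topological manifold $M$. We prove that the homotopy type of the single suspension $\Sigma F(M,k)$ depends only on the homotopy type of $M$. There is no restriction on $k$, on the dimension or on the fundamental group, and in this generality the suspension cannot be omitted. The proof reduces the problem to two points by a fiberwise construction, and then uses the symmetry of the diagonal to show that the one remaining obstruction vanishes.
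\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $d$, and for $k\ge 2$ put
$$
F(M,k):=\{(x_1,\dots,x_k)\in M^k \mid x_i\neq x_j \text{ whenever } i\ne j\}.
$$
A homotopy equivalence $f\colon M\to N$ of closed manifolds need not be injective, so it induces no evident map of configuration spaces. The homotopy invariance problem asks how much of $F(M,k)$ it nevertheless determines.

We recall what is known. Levitt \cite{L} proved that $F(M,2)$ is a homotopy invariant of $2$-connected manifolds, and Schultz's work \cite{S} gives this for simply connected smooth manifolds (see the introduction of \cite{I2}). For simply connected smooth manifolds the real homotopy type of $F(M,k)$ is invariant \cite{CW,I1}. Recently Idrissi \cite{I2} proved that $F(M,k)$ itself is invariant when $M$ is smooth and $k$-connected. On the other hand, Longoni and Salvatore \cite{LS} showed that the homotopy equivalent lens spaces $L(7,1)$ and $L(7,2)$ have inequivalent configuration spaces for every $k\ge2$.

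Suspension restores invariance. Aouina and Klein \cite{AK} proved that $\Sigma^\alpha F(M,k)$ is a homotopy invariant of closed $r$-connected PL manifolds, where
$$
\alpha=\max\big((k-2)d-r+3,\,0\big),
$$
and they saved one suspension for simple homotopy equivalences. Jourdan \cite{J} lowered the number to $k-2$ for smooth manifolds, under the hypothesis that $f\times f$ lifts to an equivalence $F(M,2)\simeq F(N,2)$. Knudsen \cite{Kn} and Malin \cite{Ma} proved that the suspension spectrum is invariant, together with its symmetric group action.

These bounds on the number of suspensions all grow with $k$. We show that one suspension is always enough. Here $\Sigma$ denotes unreduced suspension.

\begin{bigthm}\label{A}
Let $M$ and $N$ be homotopy equivalent closed connected topological manifolds. Then for every $k\ge 2$ there is a homotopy equivalence
$$
\Sigma F(M,k)\;\simeq\;\Sigma F(N,k).
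$$
\end{bigthm}

\begin{rem}
By \cite{LS}, for each $k\geq 2$ the theorem is false without the suspension. So one is the least number of suspensions that works for all closed manifolds. It is conjectured that no suspension is needed for simply connected manifolds, and we do not settle that conjecture. We also make no claim about symmetric group actions or unordered configurations.
\end{rem}

Theorem \ref{A} follows from a fiberwise statement. For a map $X\to B$, let $\Sigma_BX$ be the double mapping cylinder of $B\leftarrow X\to B$. It is a space over $B$ with two sections.

\begin{bigthm}\label{B}
Let $f\colon M\to N$ be a homotopy equivalence of closed connected topological manifolds. Then for every $k\ge2$ there is a homotopy equivalence
$$
\Sigma_{M^k}F(M,k)\;\simeq\;\Sigma_{N^k}F(N,k)
$$
which covers $f^k$ and respects both sections.
\end{bigthm}

Even for $k=2$ this has a consequence which answers a question left open by Raptis and Salvatore \cite{RS}.

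\begin{bigcor}\label{C}
The homotopy type of $F(M\times S^1,2)$ depends only on that of the closed connected manifold $M$. In particular,
$$F(L(7,1)\times S^1,2)\simeq F(L(7,2)\times S^1,2).$$
\end{bigcor}

\begin{convent}
We work in the $\infty$-category of spaces, so pushouts, pullbacks, fibers and quotients by subspaces are meant in the homotopy sense. A space $X$ over $B$ is the same as a family of spaces $X_b$ indexed by $B$, and we use families of pointed spaces and of spectra in the same way. For a map $p$ of base spaces, $p^*$ is pullback and $p_!$ is its left adjoint. The functor $Q=\Omega^\infty\Sigma^\infty$ is applied fiberwise.

The group of order two is $G=\{1,T\}$. An \emph{equivariant} object or map over a $G$-space $B$ is one over the Borel construction $B_{hG}$. Given $f$, we use $f^k$ to regard objects over $N^k$ as objects over $M^k$. Objects built from $N$ carry a prime.
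\end{convent}

\begin{out}
In \S2 we prove two lemmas on fiberwise suspension. The second allows one suspension coordinate to be used repeatedly. In \S3 these reduce Theorem \ref{B} to the case of two points. In \S4 we construct a stable equivalence in that case, compatible with the exchange of the points. In \S5 we desuspend it. The proofs are assembled in \S6.
\end{out}

\section{Fiberwise suspension}

A \emph{bipointed space} is a space $E$ with a map $S^0=\{0,1\}\to E$. The suspension $\Sigma X$ is bipointed by its poles, and a bipointed map $\Sigma X\to E$ is a family of paths from $0$ to $1$ in $E$, indexed by $X$. Put $I=\Sigma(*)$.

A \emph{bipointed object over $B$} is a family of bipointed spaces. An example is $\Sigma_BX$, with fibers $\Sigma X_b$. For maps $p\colon X\to B$, $Y\to B$ and $Z\to X$ we have
\begin{equation}\label{base}
p^*\Sigma_BY\simeq\Sigma_X(p^*Y),\qquad p_!\Sigma_XZ\simeq\Sigma_BZ .
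\end{equation}
Here $p_!$ is formed in bipointed objects, and the second formula holds because $\Sigma$ is a left adjoint.

The \emph{concatenation} $E_1\cdot E_2$ is formed by gluing the section $1$ of $E_1$ to the section $0$ of $E_2$. It is bipointed by the two remaining sections. Concatenation commutes with pullback.

\begin{lem}\label{concat}
Let $A_1,\dots,A_n$ be open subsets of $X$ whose complements are pairwise disjoint. Then
$$
\Sigma_X(A_1\cap\dots\cap A_n)\;\simeq\;\Sigma_XA_1\cdot\ldots\cdot\Sigma_XA_n
$$
as bipointed objects over $X$.
\end{lem}

\begin{proof}
For $n=2$ the right side is $X\cup_{A_1}X\cup_{A_2}X$. The middle copy of $X$ is the pushout $A_1\cup_{A_1\cap A_2}A_2$. Substituting this gives $X\cup_{A_1\cap A_2}X$. The general case follows by induction, since $A_1\cap\dots\cap A_{n-1}$ and $A_n$ cover $X$.
\end{proof}

For $p\colon X\to B$ and a bipointed object $E$ over $B$, put $X\otimes E:=p_!p^*E$. Its fiber at $b$ is obtained from $X_b\times E_b$ by collapsing $X_b\times0$ and $X_b\times 1$ to two points. Thus $X\otimes I=\Sigma_BX$. Writing $\bar E=E/S^0$, we have, fiberwise,
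$$
\overline{X\otimes E}\simeq X_+\wedge\bar E,\qquad \bar I\simeq S^1 .
$$
A map over $B$ will be called a \emph{homology equivalence} if it induces integral homology isomorphisms on all fibers.

In the next lemma $E$ need not be a suspension over $B$. It only has to become one over $X$.

\begin{lem}\label{reuse}
Let $p\colon X\to B$ and $X'\to B$ be maps, and let $\phi\colon\Sigma_BX\to\Sigma_BX'$ be a bipointed homology equivalence. Let $E$ be a bipointed object over $B$ such that $p^*E\simeq\Sigma_XZ$ for some $Z\to X$. Then there is a bipointed homology equivalence
$$
\Phi\colon X\otimes E\to X'\otimes E .
$$
\end{lem}

\begin{proof}
For $x\in X$ with image $b\in B$, the hypotheses provide bipointed maps
$$
h_x\colon E_b\xrightarrow{\ \simeq\ } Z_x\otimes I,\qquad
\phi_x\colon I\to X'_b\otimes I ,
$$
the second being the restriction of $\phi$ to the meridian through $x$. Let $\Phi_x$ be the composite
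$$
E_b\xrightarrow{h_x}Z_x\otimes I\xrightarrow{1\otimes\phi_x}Z_x\otimes X'_b\otimes I\simeq X'_b\otimes Z_x\otimes I\xrightarrow{1\otimes h_x^{-1}}X'_b\otimes E_b .
$$
Each arrow is a map of families over $X$. So we have a map $p^*E\to p^*(X'\otimes E)$, and we let $\Phi$ be its adjoint.

To check that $\Phi$ is a homology equivalence we may assume that $B$ is a point. There is an equivalence of spectra $\psi\colon\Sigma^\infty X_+\to\Sigma^\infty X'_+$ with $\Sigma^\infty\bar\phi\simeq\psi\wedge1_{S^1}$. Let $\psi_x\colon \Sigma^\infty S^0\to\Sigma^\infty X'_+$ be its restriction to $x$. By construction,
$$
\Sigma^\infty\bar\Phi_x\;\simeq\;(1\wedge\bar h_x)^{-1}\circ(\psi_x\wedge 1_{Z_{x+}\wedge S^1})\circ\bar h_x .
$$
Smashing with $\psi_x$ is a natural transformation from the identity functor of spectra to $X'_+\wedge-$. Its naturality with respect to $\bar h_x$ identifies the right side with $\psi_x\wedge1_{\bar E}$, and does so as a family over $X$. Hence $\Sigma^\infty\bar\Phi\simeq\psi\wedge1_{\bar E}$ is an equivalence. Since $\Phi$ is the identity on $S^0$, it is a homology equivalence.
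\end{proof}

\section{Reduction to two points}

Write $F_k=F(M,k)$ and $F'_k=F(N,k)$. We use the theorem of Fadell and Neuwirth \cite{FN} that $F_k\to F_{k-1}$ is a fiber bundle, with fiber $M$ minus $k-1$ points. It shows that $F_k\to F_{k-1}\times M$ is $(d-1)$-connected. By induction, the fibers of $F_k\to M^k$ are $(d-2)$-connected.

The concatenation in the next proof also occurs in Jourdan's model for $F(M\times\R,k)$ \cite[\S3]{J}. The new step is the use of Lemma \ref{reuse}.

\begin{prop}\label{reduce}
Assume $d\geq 3$. If Theorem \ref{B} holds for $f$ and $k=2$, then it holds for $f$ and all $k$.
\end{prop}

\begin{proof}
Let $k\ge3$, and assume the result for $k-1$. Put
$$
B=M^k,\qquad X=F_{k-1}\times M,\qquad X'=F'_{k-1}\times N,
$$
and let $p\colon X\to B$ be the inclusion. Pulling back the inductive equivalence along $M^k\to M^{k-1}$ gives a bipointed equivalence $\phi\colon \Sigma_BX\to\Sigma_BX'$.

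For $i<k$ let $A_i\subset B$ be the open set where $x_i\ne x_k$, and put
$$
J=\Sigma_BA_1\cdot\ldots\cdot\Sigma_BA_{k-1}.
$$
Define $J'$ similarly from $N$. The $i$-th factor of $J$ is the pullback of $\Sigma_{M^2}F_2$ along the projection to $(x_i,x_k)$. So the case of two points gives $J\simeq J'$.

Both $A_i$ and $B$ are fiber bundles over $M^{k-1}$, and $X$ is the restriction of $B$ to $F_{k-1}$. Therefore the homotopy pullback $p^*A_i$ is the intersection $A_i\cap X$. In $X$ these open sets have pairwise disjoint complements, and their intersection is $F_k$. By Lemma \ref{concat} and \eqref{base},
$$
p^*J\simeq\Sigma_XF_k,\qquad\text{and hence}\qquad X\otimes J\simeq\Sigma_BF_k .
$$
Likewise $X'\otimes J'\simeq\Sigma_BF'_k$. The first of these formulas is the hypothesis of Lemma \ref{reuse}. We obtain a bipointed homology equivalence
$$
\Sigma_BF_k\;\simeq\;X\otimes J\xrightarrow{\ \Phi\ }X'\otimes J\;\simeq\;X'\otimes J'\;\simeq\;\Sigma_BF'_k .
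$$
The fibers of its source and target are simply connected, so it is an equivalence.
\end{proof}

\section{The diagonal}

In this section and the next, $d\ge3$. Let $G$ act on $W=M\times M$ by exchanging the factors, and trivially on $M$. The diagonal $\Delta\colon M\to W$ is then equivariant.

\begin{lem}\label{nbhd}
There is a decomposition $W=V\cup_LC$ into compact $G$-invariant codimension zero submanifolds with common boundary $L$, in which $V$ is the mapping cylinder of a $G$-invariant map $\nu\colon L\to M$ onto the diagonal.
\end{lem}

\begin{proof}
If $M$ is smooth or PL, take an invariant tubular or regular neighborhood. In general we use Quinn's end theorem \cite[Theorem 1.4]{Q1}; see \cite{Q2} for its application to group actions. It says that a tame, onto, $0$-LC end of a manifold of dimension $\ge6$, over a locally compact and locally $1$-connected metric space, has a completion if its local fundamental group $\Gamma$ is locally constant and $\mathrm{Wh}(\Gamma\times\Z^n)=0$ for all $n$.

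Apply this to the end of $F_2/G$ over the diagonal. Near each point of the diagonal, $W/G$ is the product of $\R^d$ with the open cone on $\R P^{d-1}$. So the local conditions hold, with $\Gamma=\Z/2$, and the Whitehead groups vanish by \cite{BM}. A collar on the boundary of the completion gives a mapping cylinder neighborhood in $W/G$. Let $V$ be its preimage.
\end{proof}

The inclusion $C\subset F_2$ is an equivalence, and $G$ acts freely on $C$. Define equivariant bipointed objects
$$
\xi=\Sigma_ML\ \text{ over }M,\qquad E=\Sigma_WC\ \text{ over }W .
$$
We regard them as pointed by the section $0$, and we write $z$ and $e$ for their sections $1$.

By Kister's theorem \cite{Ki}, the diagonal has arbitrarily small open neighborhoods $U$ which are $\R^d$-bundles under the first projection. Interleaving these with shortened copies of $V$ gives $L\simeq U-\Delta(M)$ over $M$. Thus $\nu$ has fiber $S^{d-1}$. Forgetting the action, $\xi_x$ is the one-point compactification of the fiber $U_x\subset M$, based at infinity.

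The inclusion $L\subset C$ induces a bipointed map $\iota\colon\xi\to\Delta^*E$. Since $W\simeq M\cup_LC$, we have
$$E=W\cup_CW\simeq W\cup_LM\simeq W\cup_M\xi.$$
This says that the adjoint of $\iota$ is an equivariant equivalence of \emph{pointed} objects
$$
\Delta_!\xi\;\simeq\;E .
$$
The fiber of $\Delta$ over $(x,y)$ is the space $P_{x,y}$ of paths from $x$ to $y$. Hence, forgetting the action,
\begin{equation}\label{fiber}
E_{(x,y)}\;\simeq\;\xi_x\wedge(P_{x,y})_+
\end{equation}
as families over $W$. The action of $T$ covers reversal of paths, and $\iota$ is the inclusion of the constant path. In particular the fibers of $E$ are $(d-1)$-connected.

\subsection*{The stable equivalence}
Fiberwise stable invariance of $F_2$ is known; see \cite{K1,CKS,I2}. We need it in the following form. For a family of spectra $\cE$, let $H^\bullet(-;\cE)$ denote the spectrum of sections and $H_\bullet(-;\cE)$ the colimit.

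\begin{lem}\label{dual}
For every family of spectra $\zeta$ over $M$, the map
$$
\map_M(\Sigma^\infty\xi,\zeta)\to H^\bullet(W;\Delta_!\zeta),\qquad u\mapsto\Delta_!(u)\circ e,
$$
is an equivalence.
\end{lem}

\begin{proof}
Identify $V$ with $M$. The source is $H^\bullet(V,L;\zeta)$, and the map is the composite
$$
H^\bullet(V,L;\zeta)\to H^\bullet(V,L;\Delta^*\Delta_!\zeta)\simeq H^\bullet(W,C;\Delta_!\zeta)\to H^\bullet(W;\Delta_!\zeta).
$$
Poincar\'e--Lefschetz duality for families of spectra (see \cite{K1}) provides a stable spherical fibration $D$ over $W$ and natural equivalences
$$
H^\bullet(V,L;\cE)\simeq H_\bullet(V;\Delta^*D\wedge\cE),\qquad H^\bullet(W;\cE)\simeq H_\bullet(W;D\wedge\cE).
$$
Under these, extension by zero corresponds to the map induced by $V\subset W$. Our composite therefore becomes the canonical map
$$H_\bullet(M;\Delta^*D\wedge\zeta)\to H_\bullet(W;D\wedge\Delta_!\zeta),$$
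which is an equivalence by the projection formula.
\end{proof}

The equivalence $f\times f$ is equivariant and commutes with the diagonals. So the objects $\xi'$ and $E'\simeq\Delta_!\xi'$ built from $N$ are equivariant objects over $M$ and $W$. They come with sections $z'$, $e'$ and a map $\xi'\to\Delta^*E'$, again written $\iota$.

\begin{prop}\label{stable}
There is an equivariant equivalence $u\colon\Sigma^\infty\xi\to\Sigma^\infty\xi'$ over $M$, together with an equivariant homotopy $h$ from $\Delta_!(u)\circ e$ to $e'$.
\end{prop}

\begin{proof}
For $\zeta=\Sigma^\infty\xi'$ the equivalence of Lemma \ref{dual} is a $G$-map, so it induces an equivalence on homotopy fixed points. Let $u$ be a preimage of $e'$. Exchanging $M$ and $N$ gives a map $u'$ in the other direction. By Lemma \ref{dual} again, $u'u$ and $uu'$ are homotopic to the identity.
\end{proof}

\subsection*{A symmetric pinch map}
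For a pointed object $K$ over a $G$-space, let $\Ind K=K\vee T^*K$ be the induced equivariant object.

\begin{lem}\label{pinch}
Let $\eta$ be the pointed object $\xi$ equipped with the \emph{trivial} $G$-action. There is an equivariant pointed map $\nu^*\eta\to\Ind(\nu^*\eta)$ over $L$ whose projection to the first summand is homotopic to the identity.
\end{lem}

\begin{proof}
Take $\eta_x=U_x\cup\{\infty\}$. After shortening $V$, we may assume that for every $\ell=(y_1,y_2)\in L$ both $y_1$ and $y_2$ lie in $U_{\nu(\ell)}$. The sphere $S=\eta_{\nu(\ell)}$ is then covered by the contractible open sets $A_i=S-\{y_i\}$. These form bundles over $L$, and $T$ exchanges them. With $A=A_1\cap A_2$, we get an equivariant map
$$
S\to S/A\;\simeq\;A_1/A\vee A_2/A=\Ind(A_1/A).
$$
Its first component is $S\to S/A_2\simeq A_1/A$, which is an equivalence. Use this equivalence to identify $A_1/A$ with $S$.
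\end{proof}

\section{Desuspension}

We now prove the case of two points.

\begin{thm}\label{two}
The bipointed objects $E$ and $E'$ over $W$ are equivalent.
\end{thm}

A dimension count falls short of this by exactly one, leaving a single obstruction. It is related to Klein's obstruction to embedding the diagonal of a Poincar\'e complex \cite{K2}. The idea of bringing in the involution of $M\times M$ has precedents in \cite{Du,Cr,S}.

\subsection*{The obstruction}
Let $A$ be a $(d-1)$-connected pointed space. The map $A\to QA$ is $(2d-1)$-connected, and there is a natural isomorphism (see \cite{Mi})
$$
\pi_{2d}(QA,A)\;\cong\;\cS(A):=\big(H_dA\otimes H_dA\big)\big/\big(a\otimes b-(-1)^d\,b\otimes a\big).
$$
Now let $A$ be a family of such spaces over $X$. A \emph{stable path} between two sections of $A$ is a fiberwise path between their images in $QA$. It \emph{desuspends} if it is homotopic, relative to its ends, to a fiberwise path in $A$. The map from paths to stable paths is fiberwise a $(2d-2)$-connected map of simply connected spaces. So a stable path $\gamma$ has a primary obstruction
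$$
o(\gamma)\in H^{2d-1}(X;\cS(A)).
$$
We use the following standard properties.
\begin{itemize}
\item[(O1)] The class $o(\gamma)$ is natural in $X$ and in pointed maps of $A$. It does not change when $\gamma$ is concatenated with a path in $A$.
\item[(O2)] If $\gamma$ desuspends, then $o(\gamma)=0$. The converse holds when $X$ has no cohomology above degree $2d-1$ for any local coefficients, as is the case for $X=C$ and $X=L$.
\item[(O3)] When $X=M$, every section of $QA$ lifts to $A$ and every stable path desuspends, because $d\le 2d-2$.
\end{itemize}

Over $C$ there is a tautological path from $0$ to $e$ in $E=\Sigma_WC$. Apply $\Delta_!(u)$ to it and concatenate with the homotopy $h$ of Proposition \ref{stable}. The result is an equivariant stable path $\lambda$ from $0$ to $e'$ in $E'$, defined over $C$. Put
$$
\bar\theta=o(\lambda)\in H^{2d-1}(C/G;\cS(E')),
$$
and let $\theta\in H^{2d-1}(C;\cS(E'))$ be its pullback. We shall prove that $\theta=0$.

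Let $\kappa$ be the tautological path over $L$ from $0$ to $z$ in $\xi$. Let $\tau$ be the restriction of $h$ to the diagonal, a path from $\iota uz$ to $\iota z'$ in $Q\Delta^*E'$. Then, equivariantly, $\lambda|_L$ is the concatenation
\begin{equation}\label{onL}
\lambda|_L\;\simeq\;(\iota u\kappa)*\nu^*\tau .
\end{equation}

Next we describe the coefficients. By \eqref{fiber}, $H_d(E'_{(x,y)})$ is a sum of infinite cyclic groups, one for each $\alpha\in\pi_0P_{x,y}$. So $\cS(E')$ is a sum of cyclic groups indexed by unordered pairs $\{\alpha,\beta\}$, with repetition allowed. The summand is $\Z/2$ if $\alpha=\beta$ and $d$ is odd, and is $\Z$ otherwise.

Let $\cY\to C$ be the covering space whose fiber is the set of these pairs. The group $G$ acts freely on $\cY$, reversing paths. Let $\cO$ be the local system on $\cY$ given by the cyclic summands, tensored with the orientation system of $C$. By Poincar\'e duality we may regard
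$$
\theta\in H_1(\cY,\partial\cY;\cO),
$$
and then $\theta|_L$ corresponds to $\partial\theta\in H_0(\partial\cY;\cO)$. In the same way, the mod $2$ reduction of $\bar\theta$ is a class
$$
\bar\theta_2\in H_1(\cY/G,\partial\cY/G;\FF),
$$
whose transfer is the mod $2$ reduction of $\theta$.

Put $\pi=\pi_1M$. Since $d\ge3$, we have $\pi_1C=\pi\times\pi$, with diagonal subgroup $\pi_1L=\pi$, and $\pi_1(L/G)=\pi\times G$. At a basepoint in $L$ the classes $\alpha,\beta$ are elements of $\pi$. An element $(s,t)\in\pi\times\pi$ acts by $\alpha\mapsto s\alpha t^{-1}$, and $T$ acts by $\alpha\mapsto\alpha^{-1}$.

Every component $Y$ of $\cY$ thus contains a pair $\{1,g\}$. It is $G$-invariant, because $\{1,g^{-1}\}=\{1,g\}g^{-1}$. Choose such a $g$, and let $\partial_0Y$ be the boundary component through $\{1,g\}$. Computing stabilizers gives the following.
\begin{itemize}
\item[(Y1)] If $g=1$, then $\pi_1\partial_0Y=\pi_1Y$ is the diagonal subgroup.
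\item[(Y2)] If $g\ne1$, the orderings of the pair form an equivariant double cover $\hat Y\to Y$, with class $\chi\in H^1(Y;\FF)$. The subgroups $\pi_1\partial_0Y$ and $\ker\chi$ of $\pi_1Y$ both equal the diagonally embedded centralizer of $g$. This subgroup acts trivially on $\cO$, since it acts by a product of squares of orientation characters.
\end{itemize}

\subsection*{Restriction to the boundary}
The second assertion of the next lemma goes back to Benlian--Wagoner \cite{BW} and Dupont \cite{Du}.

\begin{lem}\label{bdry}
We have $\partial\theta=0$. Moreover $\xi\simeq\xi'$ as pointed objects over $M$, forgetting the action.
\end{lem}

\begin{proof}
Ignore the action. By (O3), $uz$ lifts to a section $z''$ of $\xi'$. Then $u\kappa$ is a stable path from $0$ to $z''$, and $\tau$ is a stable path from $\iota z''$ to $\iota z'$. The latter desuspends, by (O3) again. So \eqref{onL} and (O1) give
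$$\theta|_L=\iota_*o(u\kappa).$$
The map $\iota$ identifies $\cS(\xi')$ with the summand indexed by $\{1,1\}$. Hence $\partial\theta$ lies in the summand $H_0(\partial_0Y;\cO)$, where $Y$ is the component with $g=1$. By (Y1) this summand injects into $H_0(\cY;\cO)$. But $\partial\theta$ maps to zero there, so $\partial\theta=0$.

Since $\iota_*$ is split injective, $o(u\kappa)=0$ as well, and $u\kappa$ desuspends by (O2). A desuspension is a pointed map $\xi=\Sigma_ML\to\xi'$ which stabilizes to $u$. It is therefore an equivalence.
\end{proof}

The equivariant class need not vanish on the boundary, but we can restrict its support. A component $Z$ of $\partial\cY/G$ corresponds to an orbit of $\pi\times G$ on the set of pairs. Let $n_Z\in H_0(Z;\FF)=\FF$ be the corresponding component of $\partial\bar\theta_2$.

\begin{lem}\label{support}
Let $Z$ correspond to the orbit of $\{\alpha,\beta\}$, where $\alpha\neq1$ and $\beta\ne1$. Then $n_Z=0$ in each of the following cases:
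\begin{itemize}
\item[(a)] $\{\alpha^{-1},\beta^{-1}\}\ne\{\alpha,\beta\}$;
\item[(b)] $\beta=\alpha^{-1}$, and $\alpha$ is not conjugate to $\alpha^{-1}$.
\end{itemize}
\end{lem}

\begin{proof}
For a conjugation invariant subset $R\subset\pi$, let $\Lambda_R$ be the family over $M$ of based loops whose class lies in $R$. By \eqref{fiber}, $E'_R=\xi'\wedge(\Lambda_R)_+$ is a wedge summand of $\Delta^*E'$.

Take $R$ to be the set of conjugates of $\alpha^{\pm1}$ and $\beta^{\pm1}$. It is closed under inversion, so the projection $q\colon\Delta^*E'\to E'_R$ is equivariant. As $1\notin R$, the map $q\iota$ is constant. So $q\tau$ is an equivariant stable \emph{loop} in $E'_R$ over $M$, and \eqref{onL} gives
$$q\lambda|_L\simeq\nu^*(q\tau).$$
On coefficients, $q$ is the projection to the summands indexed by pairs in $R$. Thus $n_Z$ is a component of the mod $2$ reduction of the equivariant obstruction $o(\nu^*(q\tau))$.

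(a) Let $O$ be the orbit of $\{\alpha,\beta\}$. By naturality, $n_Z$ is pulled back from
$$H^{2d-1}(M\times BG;\FF[O]).$$
Since $T$ is central in $\pi\times G$, the hypothesis says that $G$ acts freely on $O$. Then $H^j(G;\FF[O])=0$ for $j>0$. So the cohomology of $M\times BG$ with these coefficients vanishes above degree $d$, and $n_Z=0$.

(b) We show that $\nu^*(q\tau)$ desuspends equivariantly. Let $R_0$ be the conjugacy class of $\alpha$, and put $K=E'_{R_0}$. Then $R$ is the disjoint union of $R_0$ and $R_0^{-1}$, so $E'_R\simeq\Ind K$. Stably, a finite wedge is a product. Hence an equivariant stable loop in $\Ind(\nu^*K)$ is determined, up to equivariant homotopy, by the nonequivariant homotopy class of its projection to $\nu^*K$.

By (O3), the projection of $q\tau$ to $K$ desuspends to a loop $\tau_0$ in $K$ over $M$. Give $K$ the trivial action, so that $\tau_0$ is equivariant. By Lemma \ref{bdry}, $K\simeq\eta\wedge(\Lambda_{R_0})_+$. Smashing the map of Lemma \ref{pinch} with $(\nu^*\Lambda_{R_0})_+$ therefore gives an equivariant map
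$$
\mu\colon\nu^*K\to\Ind(\nu^*K)
$$
whose first component is homotopic to the identity. Now $\mu\circ\nu^*\tau_0$ is an equivariant loop in $\Ind(\nu^*K)$ which projects to $\nu^*\tau_0$. So it is an equivariant desuspension of $\nu^*(q\tau)$, and $n_Z=0$.
\end{proof}

\subsection*{Vanishing of the obstruction}

\begin{prop}\label{vanish}
The class $\theta$ is zero.
\end{prop}

\begin{proof}
Fix a component $Y$ of $\cY$, and let $\theta_Y$ be the corresponding component of $\theta$. By Lemma \ref{bdry}, $\theta_Y$ is the image of some $y\in H_1(Y;\cO)$. We must show that $y$ comes from $\partial Y$.

This is clear if $\pi_1\partial_0Y=\pi_1Y$. By (Y1) and (Y2) we may therefore assume that $g\ne1$ and $\chi\ne0$. Then $\pi_1\partial_0Y$ has index two and acts trivially on $\cO$. The Hochschild--Serre spectral sequence gives an exact sequence
$$
H_1(\partial_0Y;\cO)\to H_1(Y;\cO)\to H_1(\Z/2;\cO)\to0 .
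$$
If $\Z/2$ acts on $\cO$ by the sign, the last group is zero and we are done. Otherwise $\cO=\Z$ is constant, the last group is $\Z/2$, and the map to it is evaluation of $\chi$. If $\chi|_{\partial Y}\ne0$, then $H_1(\partial Y)\to H_1(Y)$ is onto and again we are done. It remains to prove that
$$
\langle\chi,y\rangle=0\qquad\text{when }\chi|_{\partial Y}=0 .
$$

In this case $\hat Y\to Y$ has a continuous section $\sigma$ over $\partial Y$. Choose $\sigma$ to be equivariant over each component $Z$ of $\partial Y/G$ for which this is possible.

We claim that $n_Z=0$ for every other component. Let $\{\alpha,\beta\}$ represent such a $Z$, and let $\Gamma\subset\pi\times G$ be its stabilizer. There is no equivariant section over $Z$, so some element of $\Gamma$ exchanges $\alpha$ and $\beta$. In particular neither of them is $1$. No element of $\Gamma\cap\pi$ exchanges them, because $\chi|_{\partial Y}=0$. If $T\notin\Gamma$, then Lemma \ref{support}(a) applies. If $T\in\Gamma$, then $\Gamma=(\Gamma\cap\pi)\times G$, so $T$ exchanges $\alpha$ and $\beta$. Thus $\beta=\alpha^{-1}$. An element of $\pi$ conjugating $\alpha$ to $\alpha^{-1}$ would also exchange them, so there is none, and Lemma \ref{support}(b) applies. This proves the claim.

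Extend $\sigma$ to a set-theoretic section over all of $Y$. For a singular $1$-simplex $a$ in $Y$, let $c(a)\in\FF$ be $0$ if the lift of $a$ starting at $\sigma(a(0))$ ends at $\sigma(a(1))$, and $1$ otherwise. Then $c$ is a cocycle which represents $\chi$ and vanishes on $\partial Y$. For $b\in Y$, let $\rho(b)\in\FF$ be $0$ if $\sigma(Tb)=T\sigma(b)$, and $1$ otherwise. The function $\rho$ descends to $Y/G$, it is constant on each component $Z$ of $\partial Y/G$, and
$$
c(a)+c(Ta)=\rho(a(0))+\rho(a(1)).
$$
Modulo $2$, the class $\theta_Y$ is the transfer of the part of $\bar\theta_2$ lying in $Y/G$. Hence
$$
\langle\chi,y\rangle=\langle c,\theta_Y\rangle=\sum_{Z\subset\partial Y/G}\rho(Z)\,n_Z .
$$
In each term, either $\rho(Z)=0$ by the choice of $\sigma$, or $n_Z=0$ by the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
By Proposition \ref{vanish} and (O2), the stable path $\lambda$ desuspends, nonequivariantly, to a path from $0$ to $e'$ in $E'$ over $C$. Such a path is a bipointed map $E=\Sigma_WC\to E'$. By the definition of $\lambda$, its stabilization is the equivalence $\Delta_!(u)$. The fibers of $E$ and $E'$ are simply connected, so the map is an equivalence.
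\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{B}]
The manifolds have the same dimension $d$. If $d\le2$, then $f$ is homotopic to a homeomorphism and there is nothing to prove. If $d\geq3$, then Theorem \ref{two} is the case $k=2$, since $C\simeq F(M,2)$ over $M\times M$. Proposition \ref{reduce} gives all $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Push the equivalence of Theorem \ref{B} forward along $M^k\to *$. In other words, collapse each of the two sections to a point. By \eqref{base}, the result is an equivalence $\Sigma F(M,k)\simeq\Sigma F(N,k)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
The group structure of $S^1$ gives a homeomorphism
$$
F(M\times S^1,2)\;\cong\;S^1\times\big((M^2\times S^1)-(\Delta(M)\times\{1\})\big).
$$
The second factor is covered by the open sets $M^2\times(S^1-\{1\})$ and $F(M,2)\times A$, where $A$ is a short open arc around $1$. It is therefore equivalent to the space obtained from $\Sigma_{M^2}F(M,2)$ by gluing its two sections together. By Theorem \ref{B}, this space is a homotopy invariant of $M$.
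\end{proof}

\end{document}
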